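\documentclass[10pt,letterpaper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\head}[1]{\bigskip\centerline{\underline{#1}.}\medskip}
\newcommand{\stm}[1]{\medskip\underline{#1}.}
\newcommand{\df}[1]{\underline{#1}}

\begin{document}

\centerline{\textbf{Two-Bridge Knots in Lens Spaces With Surgeries Yielding $S^3$}}
\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Berge described the 1-bridge knots in lens spaces which have surgeries yielding $S^3$, and asked whether such a knot can need more bridges. We prove that it cannot need exactly two. Thus the Berge conjecture holds whenever the dual knot is 2-bridge. More generally, a knot of bridge number two in a lens space has rational genus at least $1/2$, and this bound is sharp.
\end{abstract}

We extend Berge's description of the knots in lens spaces with $S^3$ surgeries [Be, Theorems 2 and 3] from one bridge to two. A knot in a lens space is \df{at most $b$-bridge} if it can be isotoped to meet each Heegaard solid torus in $b$ arcs which are simultaneously parallel into the boundary.

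\stm{Theorem 1}
Let $k$ be a knot in $S^3$ on which an integer surgery yields a lens space $L$. If the dual knot $K\subset L$ is at most 2-bridge, then $K$ is at most 1-bridge and $k$ is doubly primitive.

\medskip
This follows from a statement which does not mention surgery. A \df{rational Seifert surface} of degree $P>0$ for $K$ is an oriented surface without closed components, properly embedded in the exterior of $K$, whose boundary consists of coherently oriented parallel curves meeting the meridian $P$ times in all.

\stm{Theorem 2}
Let $K$ be a knot in a lens space which is at most 2-bridge. If $K$ has a rational Seifert surface $S$ of degree $P$ with $-\chi(S)<P$, then $K$ is at most 1-bridge.

\stm{Proof of Theorem 1}
A minimal genus Seifert surface for $k$ is a rational Seifert surface for $K$ of degree $p=|H_1(L)|$, and $2g(k)-1<p$ by Greene [Gr, Theorem 1.4]. So $K$ is at most 1-bridge by Theorem 2. Removing $K$ from one of the two solid tori leaves a genus two handlebody in which the meridian of $K$ is primitive. The rest of the exterior of $K$ is a compression body. The filling which yields $S^3$ turns it into a handlebody in which the same curve is primitive and is isotopic to $k$. Q.E.D.

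\stm{Remark}
By [Be] the knot $K$ of Theorem 1 is a simple knot, determined by its homology class, and by [Gr, Theorem 1.3] $k$ is on Berge's list. The proof works equally for a knot in any homology sphere when $p\ge 2g(k)$. It also works in $S^1\times S^2$. There a knot with a lens space surgery is a spherical braid [NV, Theorem 1.1], and if it has $P$ strands then the punctured sphere has $-\chi=P-2$.

\stm{Remark}
Baker, Hoffman and Licata [BHL] generalized Berge's construction to the longitudinally jointly primitive knots, and showed that these are exactly the surgery duals of knots which are at most 2-bridge. Theorem 1 says that in $S^3$ this yields nothing new. In the Poincar\'e sphere it yields knots of tunnel number two with lens space surgeries of slope $p=2g-1$ [BH, Theorems 1 and 7]. Their duals have bridge number two and $-\chi(S)=P$, so the inequality in Theorem 2 cannot be relaxed.

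\medskip
The Berge conjecture is known for knots of tunnel number one, by Li, Moriah and Pinsky [LMP], for $p\ge 4g-1$, by Baker [Ba], and for genus at most five, by Schmalian and Sivek [SS]. A 2-bridge knot may have tunnel number two, and Theorem 1 places no condition on the genus, the slope or the homology class. Baker also asked how small the genus of a knot of bridge number $b$ can be. Theorem 2 gives the sharp bound on the rational genus for $b=2$.

We use Gabai's sweepout argument [Ga] and Scharlemann cycles [CGLS]. These were applied to rational Seifert surfaces in lens spaces in [Ba], and Step 2 of Lemma 8 is in the spirit of the annuli used there. Baker's hypothesis supplies Scharlemann cycles of length two or three. Ours supplies only cycles of unknown length, and we work instead with the single arc that remains after cutting along one. Lemma 4, which concerns this arc, is a relative of [Be, Lemma 2].

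We do not prove the Berge conjecture itself. With three or more bridges several arcs remain, and we have not been able to treat that case.

\head{Introductory Definitions and Lemmas}

From now on $K$ is a counterexample to Theorem 2, in 2-bridge position with respect to $L=V\cup_T W$. Choose $S$ with the largest Euler characteristic in its homology class, so that $S$ is incompressible, and put $N=P+\chi(S)$. Replacing $S$ by parallel copies of itself, we may assume that $N\ge5$.

\stm{Lemma 1}
If a ball meets $K$ in a single arc, then the arc is unknotted. Consequently $K$ does not lie in a ball. Nor can $K$ meet one Heegaard solid torus in a single trivial arc and the other in a single arc which misses a meridian disk.

\stm{Proof}
After disk exchanges, $S$ meets the boundary of the ball in $P$ arcs. The part of $S$ outside the ball has $\chi\le P$. If the arc is knotted, the part inside represents $P$ times a generator in the exterior of a nontrivial knot, so it has $\chi\le-P$. Then $\chi(S)\le -P$, a contradiction. In either of the other situations it follows that $K$ is at most 1-bridge. Q.E.D.

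\medskip
Number the points of $K\cap T$ as \df{vertices} $1,2,3,4$, so that $a=[1,2]$ and $c=[3,4]$ lie in $V$, while $b=[2,3]$ and $d=[4,1]$ lie in $W$. Objects in $V$ are \df{black} and objects in $W$ are \df{white}. Surfaces in $V$ or $W$ are understood to lie in the exterior of $K$. Each definition and lemma below has a counterpart with the colors exchanged. A \df{bridge arc} is an arc in $T$ which cobounds a disk, a \df{bridge disk}, with one of $a,b,c,d$ in the complement of the others.

A \df{position} of $S$ is an isotopic copy which is transverse to $T$ and meets the boundary of each vertex in $P$ points. The arcs of $S\cap T$ are \df{edges}. Since $S$ is oriented, each edge joins an odd vertex to an even one. So there are $u$ 12-edges, $u$ 34-edges, $v$ 23-edges and $v$ 41-edges, where $u+v=P$. The components of $S\cap V$ and $S\cap W$ are \df{faces}, and the arcs in which they run along $K$ are \df{corners}. As there are $2P$ edges,
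\begin{equation}
\chi(S\cap V)+\chi(S\cap W)=P+N.
\end{equation}

A black \df{feature} is a component of $\partial(S\cap V)$ which bounds an essential disk in $V$ and does not have corners on both $a$ and $c$. It is \df{empty}, a \df{monogon} or a \df{Scharlemann cycle} according as it has no corner, one corner or more. Empty features and monogons are \df{small}. An edge which is a bridge arc lies on a monogon. Indeed the boundary of the bridge disk has intersection number zero with $S$, and so can be made to follow a corner.

Circles of $S\cap T$ which are trivial in $T-K$ can be removed by disk exchanges. This creates no features, and we always do it before counting. A black disk face which is not bounded by a feature has a 41-edge, and a white one has a 12-edge. So by (1), \emph{every position has at least $N$ features}.

A boundary compression of $S\cap V$ along an arc in $T$ is realized by an isotopy of $S$ which attaches a band to $S\cap W$. Such a move creates at most two features of each color and destroys at most two.

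Let $D$ be a disk bounded by a Scharlemann cycle with $n$ corners on $a$. Cutting the exterior of $a$ in $V$ along $D$ gives a solid torus $U$ containing $c$, and the exterior of $c$ in $U$ is a handlebody. A curve on a handlebody is primitive if adding a 2-handle along it yields a handlebody [Go], so $c$ is a trivial arc in $U$. The edges of $D$ do not lie in a disk in $T$, since $V$ has no lens space summand. Suppose that they lie in an annulus. A regular neighborhood $Z$ of the union of this annulus, $a$ and $D$ is then a solid torus, in which $a$ is trivial and the core of the annulus winds $n$ times. Since $V=Z\cup U$ is a solid torus, this core is parallel to a longitude of $U$, and $Z$ is isotopic to $V$.

\stm{Lemma 2}
(i) There is no pair of disks, one black and one white, each a bridge disk or a compressing disk for $T-K$, whose boundaries are disjoint away from $K$.

(ii) No white compressing disk for $T-K$ misses both a 34-edge and the edges of a Scharlemann cycle on $a$.

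In particular no position has small features of both colors, or an empty feature of one color and a Scharlemann cycle of the other.

\stm{Proof}
(i) Two such bridge disks share exactly one vertex, and cancelling them makes $K$ at most 1-bridge. Suppose that the black disk is a compressing disk whose boundary bounds a disk $F\subset T$. If $F$ contains two vertices, they are the ends of one black arc. The white disk then misses $F$, and we replace the black disk by a bridge disk with its arc in $F$. If $F$ contains all four vertices, the white disk meets $T$ inside $F$, for otherwise $K$ would lie in a ball. We then replace the black disk by a meridian disk outside $F$. Treat the white disk in the same way. Meridians of $V$ and $W$ cannot be disjoint, so we are left with a meridian disk and a bridge disk. Pushing $K$ across the bridge disk contradicts Lemma 1.

(ii) The edges of the cycle join 1 to 2 and do not lie in a disk. So the boundary of the white disk is a meridian of $W$, the edges lie in the complementary annulus, and this meridian is a longitude of $U$. The union of $U$ and a neighborhood of the white disk is a ball meeting $K$ in $c$. By Lemma 1, $c$ is unknotted in this ball, so we can push it across the 34-edge into $W$. This contradicts the last part of Lemma 1. Q.E.D.

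\medskip
Call a position \df{admissible} if it has a black Scharlemann cycle, no small black feature, at least one white feature and at most two white monogons. By Lemma 2 it has no empty features, so every circle of $S\cap T$ is essential in $S$. Hence its faces are incompressible, and a face is a disk as soon as one of its boundary curves bounds a disk on its side of $T$.

\stm{Lemma 3}
After exchanging the colors if necessary, there is an admissible position which either has a white monogon or has at most two white features.

\stm{Proof}
Isotoping $T$ so that $a$ is very short gives a position with black monogons, and likewise there is one with white monogons. Join the first to the second by a generic isotopy. At each tangency of $S$ and $T$ at most two features of each color appear and at most two disappear. Consider the first position with a small white feature. By Lemma 2 it is not the initial one, so it has at most two. If it has a black feature, Lemma 2 shows that it is admissible and has a white monogon. Otherwise go back to the last position with a black feature. It has at most two black features, and hence at least $N-2$ white ones, all of them Scharlemann cycles. Now exchange the colors. Q.E.D.

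\medskip
We will prove Theorem 2 by showing that neither kind of position exists.

\head{Disks in the exterior of a trivial arc}

In this section $c$ is a trivial arc in a solid torus $U$, with ends $z$ and $w$, exterior $H$ and meridian $\mu$. Surfaces in $H$ are oriented, and their boundaries cross $\mu$ in one direction only. So their boundaries consist of corners along $c$, edges in $\partial U$ running from $z$ to $w$, and closed curves in $\partial U$. The \df{winding number} of an edge $E$ is the class of $c\cup E$ in $H_1(U)$.

We often use two facts. If the edges of a disk are all parallel, then there is only one and it is a bridge arc, since $U$ has no lens space summand. An edge which misses an essential disk without corners is a bridge arc, since it lies on the boundary of a ball in which $c$ is unknotted.

A maximal family $\Pi$ of disjoint nonparallel arcs from $z$ to $w$ in $\partial U$ has four members. Lift them to the universal cover, starting at one lift of $z$. Their ends are the vertices of a fundamental parallelogram in the lattice of lifts of $w$, and we call this parallelogram $\Pi$ also. For each point $\phi\in\Pi$ other than a vertex there is a flat structure on $\partial U$, with $w$ at the lattice points and $z$ at $\phi$, in which the four arcs are straight. Winding number is an affine function on the lattice, and it vanishes on a line $\Lambda$ parallel to the meridian of $U$. The barycenter $\phi_D$ of the ends of the edges of a disk $D$ lies on $\Lambda$.

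\stm{Lemma 4}
Suppose that $\Pi$ contains the edges of a disk $D\subset H$ with at least one corner. If $\phi$ is on $\Lambda$ or close enough to it, then some closed geodesic bounds a meridian disk of $U$ which misses $c$.

\stm{Proof}
If $D$ has one corner, its edge is a bridge arc which is nearly parallel to $\Lambda$. Any geodesic meridian missing this arc will do. Otherwise fix a meridian disk $\Delta$ missing $c$, and induct on the number of arcs in $D\cap\Delta$. This number is positive, since the meridian of the solid torus $H-\Delta$ has one corner. Boundary compress $D$ along an outermost arc in $\Delta$. One of the two resulting disks has corners, and its edges lie with those of $D$ in a common family $\Pi'$. By induction the lemma holds for $\Pi'$ at $\phi_D$.

The edges of $D$ are not all parallel, so their complement consists of disks and at most one annulus. Hence a homeomorphism which fixes them and acts trivially on $H_1(\partial U)$ is isotopic to the identity relative to $z$ and $w$. So $\Pi$ and $\Pi'$ give the same flat structure at $\phi_D$. The geodesic meridian is not disturbed as $z$ moves along $\Lambda$ in $\Pi$, or slightly off it. Q.E.D.

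\stm{Lemma 5}
Let $Q\subset H$ be a surface with $P$ corners. Let $E$ be an edge of $Q$ which is not a bridge arc and whose parallel class contains at least $2-\chi(Q)$ edges of $Q$.

(a) The winding number of $E$ is not zero.

\noindent Suppose also that $\rho$ is a longitude of $U$ which misses $E$, and that $\eta=\rho\cdot\partial Q$ satisfies $0\le\eta<P$.

(b) If a disk of $Q$ has $j\ge1$ corners and meets $\rho$ algebraically $r$ times, then $0\le r\le j$, and $r=0$ only if $j=1$.

(c) There is a bridge arc for $c$ which misses $\rho$.

(d) If an edge $E'$ of a disk of $Q$ crosses $\rho$ at least once and always positively, then the arc in (c) can be chosen to miss the part of $E'$ which follows its last crossing.

\stm{Proof}
As long as no curve of $\partial Q$ bounds an essential disk, simplify $Q\cap\Delta$ by compressing along innermost circles and boundary compressing along outermost arcs of $\Delta$. Cap off trivial boundary curves, and discard spheres and trivial disks. The Euler characteristic never drops, is at most $0$ before each step, and rises at each step which changes the isotopy class of $\partial Q$. So there are at most $1-\chi(Q)$ such steps. Each removes at most one edge from the class of $E$, because parallel edges are coherently oriented. The process stops, for if $Q$ misses $\Delta$ then its boundary curves are meridians of $H-\Delta$. We obtain a surface homologous to $Q$, with an edge parallel to $E$ and a boundary curve which bounds an essential disk $D$. In (b) and (d) no step is needed, and we let $D$ be the given disk. Since $E$ is not a bridge arc, no essential disk missing $E$ is without corners.

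We prove the assertion of (b) for $D$. The curves $\mu$ and $\rho$ form a basis of $H_1(H)$. So the vector $(j,r)$ of a nonseparating disk is primitive, and the vectors of two disjoint nonparallel ones have determinant $\pm1$. Cut $H$ along $D$ to get a solid torus. Each remaining boundary curve either bounds a disk or is essential and nonmeridional there, and the curves of the second kind add up to a multiple of $\partial D$ in homology. Thus $(P,\eta)$ is a positive combination of $(j,r)$ and other vectors with positive first coordinate, any two of which are equal or have determinant $\pm1$. The slopes of such vectors lie between two consecutive integers, inclusive. As $0\le\eta/P<1$, we get $0\le r/j\le1$. Primitivity gives the rest of (b).

Choose $\Pi$ to contain $E$ and the edges of $D$. Take $\phi$ on the segment from $\phi_D$ to the end of $E$, very close to $\phi_D$, and let $\alpha$ be the geodesic meridian of Lemma 4. If $E$ had winding number zero, it would be parallel to $\alpha$, would miss $\alpha$, and so would be a bridge arc. This proves (a).

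Measure height so that consecutive geodesics in the class of $\rho$, when lifted, differ by one. Then $E$ descends by an amount $h$ which is slightly less than $r/j$, or is zero if $r=0$. As $0\le h<1$, we may take $\rho$ to be a horizontal geodesic missing $E$. The curves $\alpha$ and $\rho$ cut $\partial U$ into a parallelogram, and the segment from $z$ to $w$ inside it is a bridge arc. This proves (c). The segment also descends by $h$. In (d) we have $r\ge1$, so $h>0$, while $E'$ ascends. Since $E$ and $E'$ meet $\rho$ minimally, all three can be straightened at once. The last part of $E'$ then lies below the level of $w$, and the bridge arc lies above it. Q.E.D.

\head{Towers of Scharlemann disks}

Consider an admissible position. We may assume that a black Scharlemann disk $D$ has its corners on $a$. The \df{tower} consists of the $\ell\ge1$ faces parallel to $D$. Let $Q$ be the rest of $S\cap V$, regarded as a surface in the exterior of $c$ in the solid torus $U$, with $z$ the vertex 4. Let $E$ be a 34-edge in a largest parallel class.

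\stm{Lemma 6}
The edges of the tower lie in an annulus, and the class of $E$ has at least $\ell$ edges. Lemma 5 applies to $Q$, $E$ and a longitude $\rho$ parallel to this annulus. The tower contains all the black features, and $\chi(Q)\le v$.

\stm{Proof}
A white disk face other than a monogon uses at least two of the $2P$ white corners. So $\chi(S\cap W)\le P+1$, and $\chi(Q)\ge N-\ell-1$ by (1). The 34-edges lie in a disk or an annulus, so they form at most two classes, and $u\ge2\ell$. Hence the class of $E$ has at least $\ell\ge2-\chi(Q)$ edges. It is not a class of bridge arcs, since there is no black monogon.

Suppose that the edges of $D$ do not lie in an annulus. Cutting the meridian of $a$ along the tower gives arcs in $\partial U$ which join the two copies of $D$. They fill $\partial U$, so they fall into at least three parallel classes. As $a$ is trivial, its meridian is a primitive element $yx^{k_1}\cdots yx^{k_n}$ in the fundamental group of the exterior of $a$, where $x$ generates $\pi_1(U)$ and $y$ is dual to $D$. By [CMZ] the exponents $k_i$ in such a primitive word take at most two values. So two nonparallel arcs combine to form a meridian $\gamma$ of $U$. This curve misses $E$, so $\gamma\cdot\partial Q$ is $\pm P$ times the winding number of $E$. But the two arcs cross $\partial Q$ in opposite directions, each fewer than $P$ times. So $E$ has winding number zero, contrary to Lemma 5(a).

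Thus the edges lie in an annulus. Let $\rho$ run just outside them. It crosses fewer than $P$ edges at vertex 1 in one direction and fewer than $P$ at vertex 2 in the other. So we can orient it with $0\le\eta<P$. A Scharlemann disk on $a$ outside the tower would be an essential disk without corners on $c$, making $E$ a bridge arc. By Lemma 5(b), a disk of $Q$ with only 34-edges would be a monogon. So each disk of $Q$ contains a 41-edge. Q.E.D.

\medskip
The edges of the tower form two classes in $T$, if we ignore vertices 3 and 4. The edges of one class, with all the edges between them, form a \df{cluster}. Each cluster has at least $\ell$ edges. The complement of the two clusters is an annulus $A$. Each of its two \df{sides} consists of two edges, an angle at vertex 1 and an angle at vertex 2. Each of the four edges of $\partial A$ has an \df{opposite} edge, which is on the other side and in the other cluster. Opposite edges belong to the same outermost disk of the tower.

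For the rest of this section assume that no bigon bounded by 12-edges contains a vertex. The arcs of $\partial Q$ which lie outside $A$ then form two parallel families in $\partial U$, and we call these arcs \df{runs}. A run leaves $A$ at vertex 1 on one side, crosses $\rho$ once, and returns at vertex 2 on the other side. An edge of $Q$ in $\partial U$ is either a 34-edge or a \df{long edge}. A long edge consists of a 41-edge, then some runs connected by 12-edges, and then a 23-edge.

A \df{turn} is a 12-edge inside $A$ with both ends on the same side. It is parallel to an edge $\sigma$ of $\partial A$. The two runs attached to the turn nearest $\sigma$ follow the outermost disk, and end next to the opposite edge $\sigma'$. Further turns along $\sigma$ give nested runs. There cannot be turns along both $\sigma$ and $\sigma'$, since they would close up to give another disk of the tower.

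\stm{Lemma 7}
If there is a turn along $\sigma$, then an isotopy of $S$ adds a disk to the tower. The turn nearest $\sigma$ becomes an edge of the tower. The two edges next to $\sigma'$, at vertices 1 and 2, are cut and rejoined to form an edge of the tower and one other edge. No other edge changes, $\chi(Q)$ is unchanged, and no white feature is created.

\stm{Proof}
The turn, its two runs and an arc parallel to $\sigma'$ form a curve parallel to the boundary of the outermost disk. So they give a boundary compression of $S\cap V$ with the stated effect. The white face which receives the band contains the new 12-edge, so it has corners on both $b$ and $d$. As $S$ is incompressible, none of its new boundary curves is a feature. Q.E.D.

\medskip
We call this move \df{extending} the tower.

\head{A tower and a monogon}

\stm{Lemma 8}
No admissible position has a white monogon.

\stm{Proof}
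Suppose that one does. Reversing $K$ if necessary, we may assume that the monogon is on $b$. Let $\epsilon$ be its edge. Cutting along the monogon leaves the exterior of $d$ in a solid torus. Let $R$ be $S\cap W$ with the $m\le2$ parallel copies of the monogon deleted. In the new solid torus $R$ has $P$ edges. These are the 41-edges and $u$ long edges, each of which begins with a 34-edge and ends with a 12-edge. By (1),
\begin{equation}
N=\ell+m+\chi(Q)+\chi(R)-P.
\end{equation}

\medskip
\underline{Step 1}. \emph{No bigon bounded by 12-edges contains a vertex.}

Such a bigon would contain both 3 and 4. The 34-edges would then be parallel, and the 23-edges would all be parallel to $\epsilon$, so $v=m$. The two clusters give two distinct classes of long edges of $R$, each with at least $\ell$ members. If every disk of $R$ has an edge outside one fixed class, then $\chi(R)\le P-\ell$. Then (2) and Lemma 6 give $N\le m+v\le4$, which is false. So each class contains all the edges of some disk, and both are classes of bridge arcs for $d$. A curve parallel to their union then bounds a meridian disk of $W$ missing $K$, and we may take this curve in $A$. This contradicts Lemma 2(ii).

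\medskip
\underline{Step 2}. \emph{There is no white bigon with corners $b$ and $d$ whose 12-edge is parallel to an edge of the tower.}

Suppose there is. Band it to a copy of the monogon along $b$. This gives a bridge disk for $d$, disjoint from that for $b$, whose arc follows the 12-edge, then $\epsilon$, then the 34-edge. After an isotopy, the bridge arcs of $b$ and $d$ are disjoint and leave the core of $T-A$ on the same side. So $b$ and $d$ are spanning arcs of an annulus in $W$ which joins the core of $T-A$ to a core of $A$ through vertices 3 and 4.

By Lemma 5(c), $c$ has a bridge disk in $U$ whose arc lies in $A$. Let $Z'$ be a regular neighborhood of the union of $Z$, the annulus in $W$, and a slightly shrunken copy of $A$. Then $Z'$ is isotopic to $Z$, so it is a Heegaard solid torus, and it meets $K$ in the trivial arc $d\cup a\cup b$. The bridge disk of $c$ lies outside $Z'$, with its arc on $\partial Z'$. So $K$ is at most 1-bridge, a contradiction.

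\medskip
\underline{Step 3}. \emph{$\chi(Q)\ge N-1$, and so $v>m$.}

Give weight $0$ to each 34-edge, weight $1$ to each 12-edge not parallel to an edge of the tower, and weight $1/2$ to all other edges. The total weight is at most $P-\ell$. A white disk has as many 12-edges as 34-edges. So by Step 2, each white disk face other than a monogon has weight at least $1$. Hence $\chi(S\cap W)\le P-\ell+1$. Now apply (1) and Lemma 6.

\medskip
Call the side of $A$ on which $\epsilon$ ends the top. Extending the tower along a turn on the top does not affect $\epsilon$, and by Lemmas 2 and 7 the position stays admissible. So we may assume that there are no turns on the top. Let $f$ be the number of 41-edges which end on the top.

\medskip
\underline{Step 4}. \emph{$\chi(Q)>f$.}

By Step 3 we may assume that $f>0$. Let $F$ be one of these edges. All $f$ of them are parallel. Otherwise two of them would enclose vertex 3 in a disk adjacent to the top, making all the 23-edges parallel to $\epsilon$ and $v=m$.

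The arc $\epsilon\cup E\cup F$ cuts off from $A$ a quadrilateral whose fourth side is an edge of the tower. Consider the $\ell$ corners on $b$ which come next after the monogons in the direction of this quadrilateral. Each joins a 34-edge parallel to $E$ to a 12-edge parallel to that edge of the tower. So they give $\ell$ long edges of $R$ parallel to $F$. These are not bridge arcs, by Step 2. Hence every disk of $R$ has an edge outside their class, and $\chi(R)\le P-f-\ell$. Now (2) gives $\chi(Q)\ge f+N-m$.

\medskip
By Step 4, some disk of $Q$ has all its long edges leaving $A$ first through the bottom. It has at least one long edge $E'$. There are no turns on the top, so all the runs of this disk cross $\rho$ in the same direction. By Lemma 5(b) this is the positive direction. By Lemma 5(d), $c$ has a bridge arc in $A$ which misses the final 23-edge $\delta$ of $E'$.

Both $\delta$ and $\epsilon$ join the top to vertex 3. Both miss the union of $E$ and the initial 41-edge of $E'$, which is an arc joining vertex 3 to the bottom. So $\delta$ and $\epsilon$ differ only by sliding their ends along the top, and the bridge arc can be made to miss $\epsilon$. This contradicts Lemma 2(i). Q.E.D.

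\head{Two towers}

\stm{Lemma 9}
No admissible position has at most two white features.

\stm{Proof}
Suppose that one does. By Lemma 8 it has no monogons, so it is also admissible with the colors exchanged. The white features therefore form a tower of $\ell'\le2$ disks, which we may take to be on $b$. Lemmas 6 and 7 apply to it with vertices 1 and 3 exchanged. The edges of the black tower follow an essential loop through 1 and 2, and those of the white tower follow an essential loop through 2 and 3. So no bigon of 12-edges or of 23-edges contains a vertex. By Lemmas 2 and 8, no move which leaves a disk in each tower can create a small feature.

Let $R$ be the rest of $S\cap W$ and let $\rho'$ be the white longitude. The surface $R$ has $u$ long edges, each beginning with a 34-edge and ending with a 12-edge. From (1) and $\chi(Q)\le v$ we get
\[
\chi(R)\ge u-\ell+N-\ell'>u-\ell.
\]
Call a long edge of $R$ \df{idle} if it is parallel to a 41-edge or meets $\rho'$ negatively. If all the long edges of a disk of $R$ were idle, then by Lemma 5(b) a 41-edge would be a bridge arc. So fewer than $\ell$ long edges are idle. Hence:

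\smallskip
$(*)$ \emph{In each black cluster there ends a long edge of $R$ which is not idle.}
\smallskip

The two loops meet only at vertex 2, where they either touch or cross.

\medskip
I) \underline{The loops touch}.

They cut off a quadrilateral $\Omega$ with angles at $2,1,2,3$. Call the side of the white annulus which contains these angles at 2 and 3 the near side. Both black clusters begin on the near side.

Suppose first that vertex 4 lies in $\Omega$. Then every long edge of $R$ begins with a run to the far side, where it either ends or turns. Those which turn along an edge $\sigma$ come back to $\Omega$, nested, next to the opposite edge $\sigma'$. There is no turn along $\sigma'$, so they meet 12-edges parallel to the adjacent black cluster and then the edges of that cluster. Those which end in this way are parallel to the 41-edges. By $(*)$ they do not exhaust the cluster, so all of them end in this way. Thus every long edge which ends in a black cluster is idle, contrary to $(*)$.

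Suppose next that vertex 4 is not in $\Omega$. The edges at the angle of vertex 3 in $\Omega$ are then white turns. Extend the white tower along these until none is left. The opposite edges are on the far side, so the black tower is untouched, and $\chi(R)$ stays positive. Now all white runs go from the far side to the near side. Apply Lemma 5(d) to a long edge of a disk of $R$. It gives a bridge arc for $d$ in the white annulus which misses a 12-edge from the near side to vertex 1. This 12-edge is parallel to an edge of the black tower, and there is no vertex in $\Omega$. So the bridge arc can be isotoped off all the edges of the black tower.

Push any twisting of the bridge disk about $d$ to the end at vertex 4, so that the disk misses the corners of $S$. Boundary compress $S\cap W$ along outermost arcs of its intersection with the bridge disk, and finally, if necessary, along a parallel copy of that disk. These moves leave both towers in place and eventually create a white monogon. The first position with one contradicts Lemma 8.

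\medskip
II) \underline{The loops cross}.

The complement of the four clusters is a square containing vertex 4. It has angles of vertex 1 at the middle of its left and right sides, and angles of vertex 3 at the middle of its top and bottom. It has angles of vertex 2 at NW, NE, SW and SE. For either tower, opposite edges are exchanged by the half turn of the square.

A white run is an \df{up run} or a \df{down run} according as it leaves through the top or the bottom. Taken from left to right, the up runs return through SE, then the lower black cluster, then SW. The down runs return through NE, then the upper black cluster, then NW. After a reflection we may assume that up runs cross $\rho'$ positively. We make three observations.

\smallskip
(1) \emph{All the 41-edges go to the same side, which we take to be the left.}

Otherwise they separate the top from the bottom, and the runs of each long edge alternate. A long edge ending in the upper cluster then meets $\rho'$ algebraically $-1$ or $0$ times. In the latter case it is parallel to one of the two classes of 41-edges. This contradicts $(*)$.

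\smallskip
(2) \emph{There is a white turn on the left.}

Suppose not. Then the 34-edges going to the top are the leftmost edges there, and their runs are the first to return through SE. Those long edges which turn at once at SE come back through NW, which then contains only 12-edges, and next through the upper cluster. Those which end there are parallel to the 41-edges. By $(*)$ they do not exhaust the cluster. So a long edge which leaves through the top and turns at once is idle. The same holds for the bottom.

Let $E'$ be a long edge which ends in the upper cluster and is not idle. It ends with a down run, so it contains an up run, and its last up run is followed by a turn at SE. This is not its first run, so this run lies to the right of all those that come from 34-edges. Hence every long edge which leaves through the top turns at once, and $E'$ must leave through the bottom. Its first up run is preceded by a turn at NE, and this by a down run. If that down run is not its first run, then as before every long edge which leaves through the bottom turns at once. In either case $E'$ turns at once and is idle, a contradiction.

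\smallskip
(3) \emph{There is a black turn on the right.}

Every long edge of $Q$ first leaves the square through the left side, and such runs return on the right. Some long edge of $Q$ ends in the white cluster adjacent to NW and SW, and its last run leaves through the right side. So at some point it follows a 12-edge from NE or SE to the right side, and this is a turn.

\smallskip
These observations hold in every position of type II with $\ell'\le2$. Extending a tower alters at most one of the $v\ge2$ 41-edges, so it does not change their side. Among all such positions choose one which maximizes $\ell+\ell'$, then minimizes the number of white turns on the left, and then minimizes $\ell'$.

If $\ell'=2$, extend the black tower along a turn on the right, say at SE. By maximality this destroys a white disk, so no edge lay inside the angle NW. The surviving edges of the destroyed disk lie in the white clusters, except for one which becomes a turn at SE. The one new edge outside the towers joins the top to vertex 4 or to an angle other than NW. So $\ell+\ell'$ and the number of white turns on the left are unchanged, while $\ell'$ drops.

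If $\ell'=1$, extend the white tower along a turn on the left. The black tower survives, since $\ell\ge N-1$. By maximality it loses a disk, so the one new edge outside the towers ends at vertex 1. Thus $\ell+\ell'$ is unchanged and there is one less white turn on the left.

Both cases contradict our choice. Q.E.D.

\stm{Proof of Theorem 2}
A counterexample has a position as in Lemma 3. Lemmas 8 and 9 show that there is no such position. Q.E.D.

\medskip
Greene and Ni [GN] suggested that simple knots of rational genus less than $1/2$ might be the only genus minimizers in their homology classes. In view of Theorem 2, the following form of that problem is open only for bridge number three or more. An affirmative answer would prove the Berge conjecture.

\stm{Question}
If a knot in a lens space has a rational Seifert surface $S$ of degree $P$ with $-\chi(S)<P$, is it at most 1-bridge?

\bigskip
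\underline{References}.

\begin{description}
\setlength{\itemsep}{0pt}
\item[{[Ba]}] K. L. Baker, Small genus knots in lens spaces have small bridge number, Algebr. Geom. Topol. 6 (2006), 1519--1621.
\item[{[BH]}] K. L. Baker, with an appendix by N. R. Hoffman, The Poincar\'e homology sphere, lens space surgeries, and some knots with tunnel number two, arXiv:1504.06682.
\item[{[BHL]}] K. L. Baker, N. R. Hoffman and J. E. Licata, Jointly primitive knots and surgeries between lens spaces, Comm. Anal. Geom.
\item[{[Be]}] J. Berge, Some knots with surgeries yielding lens spaces, arXiv:1802.09722.
\item[{[CMZ]}] M. Cohen, W. Metzler and A. Zimmermann, What does a basis of $F(a,b)$ look like?, Math. Ann. 257 (1981), 435--445.
\item[{[CGLS]}] M. Culler, C. McA. Gordon, J. Luecke and P. B. Shalen, Dehn surgery on knots, Ann. of Math. 125 (1987), 237--300.
\item[{[Ga]}] D. Gabai, Foliations and the topology of 3-manifolds III, J. Differential Geom. 26 (1987), 479--536.
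\item[{[Go]}] C. McA. Gordon, On primitive sets of loops in the boundary of a handlebody, Topology Appl. 27 (1987), 285--299.
\item[{[Gr]}] J. E. Greene, The lens space realization problem, Ann. of Math. 177 (2013), 449--511.
\item[{[GN]}] J. E. Greene and Y. Ni, Non-simple genus minimizers in lens spaces, arXiv:1305.0517.
\item[{[LMP]}] T. Li, Y. Moriah and T. Pinsky, Tunnel number one knots satisfy the Berge conjecture, Geom. Topol. 29 (2025), 3271--3343.
\item[{[NV]}] Y. Ni and F. Vafaee, Null surgery on knots in L-spaces, arXiv:1608.07050.
\item[{[SS]}] M. Schmalian and S. Sivek, Lens space surgeries on knots of small genus, arXiv:2609.39260.
\end{description}

\end{document}
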